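\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\ZR{\mathbb R}
\def\ZT{\mathbb T}
\def\ZZ{\mathbb Z}
\def\ZS{\mathbb S}
\def\ZB{\mathbb B}
\def\ZI{\mathbb I}
\def\CC{\mathcal C}
\def\CD{\mathcal D}
\def\CE{\mathcal E}
\def\CN{\mathcal N}
\def\CX{\mathcal X}
\def\BM{\mathbf M}
\def\BP{\mathbf P}
\def\BQ{\mathbf Q}
\def\BT{\mathbf T}
\def\BF{\mathbf F}

\begin{document}
\title{Rectangular Fourier sums in almost every coordinate system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Carleson--Hunt theorem for the unrestricted rectangular sums of multiple Fourier series and integrals in almost every coordinate system. If $f\in L^p$, $1<p<\infty$, then for almost every rotation of the axes these sums converge to $f$ almost everywhere. In a fixed coordinate system this is false even for continuous functions, by Fefferman's example. More generally, convergence holds over polytopes with independently moving faces, whenever the normals avoid a set of directions that depends only on $f$ and has less than full Hausdorff dimension.
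\end{abstract}
\maketitle

\section{Introduction}

In 1966 Carleson \cite{Car} proved that the Fourier series of a function in $L^2(\ZT)$ converges almost everywhere, and Hunt \cite{Hunt} extended this to $L^p$, $p>1$. A few years later Tevzadze \cite{Tev}, Sj\"olin \cite{Sjo} and Fefferman \cite{Fef2} obtained such theorems for multiple series summed over cubes or over the dilates of a fixed polygon.

For rectangles whose sides tend to infinity independently (Pringsheim convergence) the theorem is false. In 1971 Fefferman \cite{Fef1} constructed a continuous function on $\ZT^2$ whose rectangular sums diverge everywhere. Positive results have since required extra smoothness of the function or a restriction on the rectangles. Bakhvalov \cite{Bakh} showed that divergence persists when the ratio of the sides stays close to $1$. Goginava \cite{Gog} recently obtained divergence in $L^2$ for ratios tending to $1$.

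The maximal rectangular sum is essentially the maximal modulation of the multiple Hilbert transform. Karagulyan \cite{Kar} developed an abstract theory in which the maximal modulation of a bounded oscillation operator has a sparse bound as soon as it satisfies a weak type inequality. In the multi-parameter case the weak type inequality itself fails. The purpose of this paper is to show that the failure is caused by an exceptional position of the axes relative to the function.

The role of the axes was first examined in the theory of differentiation. Zygmund asked whether the integral of any $f\in L^1(\ZR^2)$ becomes strongly differentiable after a suitable rotation, and Marstrand \cite{Mar} gave a negative answer (see \cite{OC} for later work). For Fourier sums Dragoshanskii \cite{Dra} showed that a rotation through $\pi/4$ can destroy almost everywhere rectangular convergence. Nonlinear changes of variables were studied in \cite{GK,Sah}. To our knowledge, it was not known whether every continuous function has even one orthogonal coordinate system in which its rectangular sums converge almost everywhere. We prove that almost every system has this property.

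Let $d\ge2$, let $\ZS$ be the unit sphere of $\ZR^d$, and let $X$ be either $\ZT^d=\ZR^d/\ZZ^d$ or $\ZR^d$. Put $e(t)=e^{2\pi it}$. For a bounded convex polytope $\Pi\subset\ZR^d$ and $f\in L^p(X)$, $1<p<\infty$, we set
\begin{equation*}
S_\Pi f(x)=\sum_{n\in\Pi\cap\ZZ^d}\hat f(n)e(n\cdot x)\quad\text{or}\quad S_\Pi f=f*\check\ZI_\Pi
\end{equation*}
respectively. The convolution is defined everywhere, since $\check\ZI_\Pi\in L^{p'}(\ZR^d)$.

\begin{definition}
Let a finite set $V\subset\ZS$ span $\ZR^d$. A $V$-polytope is a set
\begin{equation*}
\Pi=\{\xi\in\ZR^d:\ a_v\le v\cdot\xi\le b_v\text{ for all }v\in V\}.
\end{equation*}
We write $\Pi\to\ZR^d$ if all $a_v\to-\infty$ and all $b_v\to+\infty$, independently of each other. We denote $S_V^*f=\sup_\Pi|S_\Pi f|$, the supremum being over all $V$-polytopes.
\end{definition}

\begin{theorem}\label{T1}
There is $\varepsilon_d>0$ with the following property. For any $f\in L^p(X)$, $1<p<\infty$, there is a set $\CE\subset\ZS$ of Hausdorff dimension at most $d-1-\varepsilon_d$ such that for every finite spanning set $V\subset\ZS\setminus\CE$ we have $S_V^*f\in L^p(X)$ and
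\begin{equation*}
\lim_{\Pi\to\ZR^d}S_\Pi f(x)=f(x)\quad\text{a.e.},
\end{equation*}
where $\Pi$ runs over all $V$-polytopes.
\end{theorem}

For $\Theta\in SO(d)$ let $V(\Theta)$ be the set of columns of $\Theta$. The $V(\Theta)$-polytopes are the rectangles parallel to the rotated axes, so Theorem \ref{T1} gives their unrestricted convergence for almost every $\Theta$. The corresponding maximal inequality also holds.

\begin{theorem}\label{T2}
If $1<p<\infty$ and $f\in L^p(X)$, then
\begin{equation*}
\int_{SO(d)}\|S^*_{V(\Theta)}f\|_p^p\,d\Theta\le C_{p,d}\|f\|_p^p.
\end{equation*}
\end{theorem}

One may also keep the axes and rotate the function.

\begin{theorem}\label{T3}
Let $f\in L^p(\ZR^d)$, $p>1$, vanish for $|x|>r$, where $r<1/2$. Then for almost every $\Theta\in SO(d)$ the ordinary Fourier series of $f\circ\Theta$ on $[-1/2,1/2]^d$ converges to $f\circ\Theta$ almost everywhere in the sense of Pringsheim.
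\end{theorem}

\begin{remark}
By Fefferman's example the set $\CE$ cannot be omitted. The range $p>1$ is sharp: if $f(x)=g(x_1)$, where $g\in L^1(\ZT)$ is Kolmogorov's function, then the sums diverge for every $V$. We do not determine the best value of $\varepsilon_d$.
\end{remark}

These theorems follow from an estimate for a single face of the polytope. Fix a smooth function $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,\infty)$. Then $\psi(t)=\chi(2t)-\chi(t)$ is supported in $[-1,-1/4]$. We write $\sigma(D)$ for the Fourier multiplier with symbol $\sigma$. Let $\CD(\ZT^d)$ be the space of trigonometric polynomials and $\CD(\ZR^d)=\{f:\hat f\in C_c^\infty\}$.

\begin{definition}
Let $v\in\ZS$ and $W=(w_1,\dots,w_m)$, where $w_j\in\ZR^d$, $|w_j|\le2$. For $\lambda\in\ZR$, $\mu\in\ZR^m$ and $k\in\ZZ$ put
\begin{equation}\label{sigma}
\sigma_k(\xi)=\psi\big(2^k(v\cdot\xi-\lambda)\big)\prod_{j=1}^m\chi\big(2^k(w_j\cdot\xi-\mu_j)\big).
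\end{equation}
The face operator is
\begin{equation*}
\CC_{v,W}f=\sup_{\lambda,\mu,J}\Big|\sum_{k\in J}\sigma_k(D)f\Big|,
\end{equation*}
where $J$ runs over the finite intervals of integers.
\end{definition}

\begin{definition}
A Borel probability measure $\nu$ on $\ZS$ is $\varepsilon$-regular if $\nu(B(v,r))\le C_\nu r^{d-1-\varepsilon}$ for all balls $B(v,r)$.
\end{definition}

\begin{theorem}\label{T4}
There is $\varepsilon_d>0$ such that for every $\varepsilon_d$-regular measure $\nu$, every $m\ge1$ and $1<p<\infty$,
\begin{equation*}
\int_\ZS\sup_W\|\CC_{v,W}f\|_p^p\,d\nu(v)\le C\|f\|_p^p,\quad f\in\CD(X),
\end{equation*}
where $C$ depends only on $d,m,p$ and $C_\nu$.
\end{theorem}

Fefferman's example is built from the functions $e(Nx_1x_2)$. Such a function is a pure exponential on each line parallel to an axis, although all its Fourier coefficients are small. In Section \ref{S3} we prove that this can happen only for few directions. In Section \ref{S4} we make the statement uniform over all places and scales. Thus for most $v$ a face interacts strongly with $f$ only when it passes near a point of a short list of frequencies. Section \ref{S5} treats one such frequency, and Section \ref{S6} combines the estimates.

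Several ideas in the proof are borrowed. Grouping the scales by the size of local Fourier coefficients, and replacing $f$ by a small function in each group, goes back to Carleson \cite{Car}. A short one-dimensional proof of this kind was recently given by Fragkos and Krause \cite{FK}, and Section \ref{S6} has the same outline. Lemma \ref{L41} is a Bessel inequality of the type used by Lacey and Thiele \cite{LT}. Section \ref{S3} uses additive quadruples as in Gowers \cite{Gow} and the energy argument of Kaufman \cite{Kau}. Lemma \ref{L53} follows the method of \cite{DR} for rough kernels. The main new ingredients are Theorems \ref{T31} and \ref{T41}.

\section{Notation and some known inequalities}

The relation $a\lesssim b$ means $a\le Cb$, where $C$ may depend on $d$, $m$, $C_\nu$ and the exponents involved. It never depends on $v,W,\lambda,\mu$, the functions or the scales. We write $dv$ for surface measure on $\ZS$, and $\ZB$ for the unit ball.

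Fix $\phi\in C_c^\infty(-4,4)$ equal to $1$ on $[-2,2]$, and $\Phi\in C_c^\infty(2\ZB)$ equal to $1$ on $\ZB$. For $w\in\ZR^d$ put $D_w=w\cdot D$, so that
\begin{equation*}
\theta(D_w)g(x)=\int_\ZR\check\theta(t)g(x-tw)\,dt.
\end{equation*}
Let $M$ be the Hardy--Littlewood maximal operator and
\begin{equation*}
M_wg(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|g(x-tw)|\,dt.
\end{equation*}

We use the following classical facts for $1<p,q<\infty$. They follow from the $A_p$-weighted inequalities by extrapolation (see \cite{FS,CMP}), applied on each line in the directional cases.
\begin{enumerate}
\item[I1)] The operators $M$ and $M_w$ are bounded on $L^p(\ell^q)$ and on $L^p(\ell^q(\ell^2))$, uniformly in $w$.
\item[I2)] Let $\Delta_k=\theta(2^kD_v)$ with $\theta\in C_c^\infty(\ZR\setminus\{0\})$. Then $g\mapsto(\Delta_kg)_k$ is bounded from $L^p(\ell^q)$ to $L^p(\ell^q(\ell^2))$, and $(g_k)_k\mapsto\sum_k\Delta_kg_k$ is bounded in the opposite direction, uniformly in $v$.
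\end{enumerate}
Let $A_i$ be convolution with $2^{-id}(1+2^{-i}|y|)^{-d-1}$, and let
\begin{equation*}
A_i^vg(x)=\int_\ZR2^{-i}(1+2^{-i}|t|)^{-2}g(x-tv)\,dt.
\end{equation*}
These operators are self-adjoint and dominated by $M$ and $M_v$ respectively. By I1) and duality, nonnegative functions $g_{i,T}$ satisfy
\begin{equation}\label{dual}
\Big\|\Big(\sum_iA_ig_{i,T}\Big)_T\Big\|_{L^p(\ell^q)}\lesssim\Big\|\Big(\sum_ig_{i,T}\Big)_T\Big\|_{L^p(\ell^q)},
\end{equation}
and the same is true for $A_i^v$.

If $\nu$ is $\varepsilon$-regular with $\varepsilon\le1/2$, then
\begin{equation}\label{band}
\nu\{v:\ |v\cdot\xi|\le t|\xi|\}\lesssim t^{1/2},\quad\xi\ne0,\ t>0,
\end{equation}
because for $t\le1$ this band is covered by $O(t^{2-d})$ balls of radius $t$.

\section{Some properties of the modulated X-ray transform}\label{S3}

For a bounded Borel function $g$ with compact support define
\begin{equation*}
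\CX g(y,v)=\sup_{\lambda\in\ZR}\Big|\int_\ZR g(y+tv)e(-\lambda t)\,dt\Big|.
\end{equation*}
This is a function of the line $y+\ZR v$. Its norms are taken with respect to $dy\,dv$, where $v\in\ZS$ and $y\in v^\perp$. All sets and functions in this section are Borel.

\begin{lemma}\label{L31}
Let $Y\subset[-1,1]$, $N:Y\to\ZR$, $|b|\le\ZI_Y$ and
\begin{equation*}
h_{\alpha,\beta}(t)=b(t)e\big((\alpha+\beta t)N(t)\big).
\end{equation*}
Then for every unit square $Q\subset\ZR^2$
\begin{equation*}
\Big(\int_Q\|\hat h_{\alpha,\beta}\|_4^4\,d\alpha\,d\beta\Big)^2\lesssim\iint_{Y\times Y}\frac{dt\,dt'}{|t-t'|^{1/2}(1+|N(t)-N(t')|)^{1/2}}.
\end{equation*}
\end{lemma}

\begin{proof}
On the set $Z=\{(c,s):c\pm s\in Y\}\subset[-1,1]^2$ define
\begin{equation*}
A(c,s)=N(c+s)+N(c-s),\quad B(c,s)=s\big(N(c+s)-N(c-s)\big).
\end{equation*}
For $h=h_{\alpha,\beta}$ we have
\begin{equation*}
\|\hat h\|_4^4=2\iiint h(c+s)h(c-s)\overline{h(c+t)h(c-t)}\,dc\,ds\,dt.
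\end{equation*}
The parameters enter the integrand only through $e(\alpha\Delta A+\beta(c\Delta A+\Delta B))$, where $\Delta A=A(c,s)-A(c,t)$ and $\Delta B=B(c,s)-B(c,t)$. Majorize $\ZI_Q$ by a nonnegative integrable function whose Fourier transform is supported in $[-1,1]^2$. After integration in $\alpha,\beta$ only the triples with $|\Delta A|\le1$ and $|\Delta B|\le2$ remain. For $z=(c,s)\in Z$ let $Y_z$ be the set of points $c+t$ such that $(c,t)\in Z$ and these two inequalities hold. By the Cauchy--Schwarz inequality,
\begin{equation}\label{a1}
\Big(\int_Q\|\hat h_{\alpha,\beta}\|_4^4\Big)^2\lesssim\Big(\int_Z|Y_z|\,dz\Big)^2\le2\iint_{Z\times Z}|Y_z\cap Y_{z'}|\,dz\,dz'.
\end{equation}
Since $2tN(c+t)=tA(c,t)+B(c,t)$, every $y\in Y_z$ satisfies
\begin{equation*}
|2(y-c)N(y)-(y-c)A(z)-B(z)|\le3.
\end{equation*}
Write the same inequality for $z'=(c',s')$ and eliminate $N(y)$. We find that the polynomial
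\begin{equation*}
u(y)=(y-c)(y-c')\big(A(z)-A(z')\big)+(y-c')B(z)-(y-c)B(z')
\end{equation*}
satisfies $|u|\le12$ on $Y_z\cap Y_{z'}$. Lagrange interpolation at three well separated points of this set gives
\begin{equation*}
|c-c'||B(z)|=|u(c)|\lesssim|Y_z\cap Y_{z'}|^{-2}.
\end{equation*}
Hence
\begin{equation*}
\int_Z|Y_z\cap Y_{z'}|\,dz'\lesssim\min\{1,|B(z)|^{-1/2}\}\lesssim\frac{|s|^{-1/2}}{(1+|N(c+s)-N(c-s)|)^{1/2}}.
\end{equation*}
Substituting this in \eqref{a1} proves the lemma.
\end{proof}

\begin{lemma}\label{L32}
Let $Y$ be a subset of the unit ball of $\ZR^{d-1}$, $|b|\le\ZI_Y$ and $0<\kappa\le1$. Suppose that $N:Y\to\ZR$ satisfies
\begin{equation*}
|\{y\in Y:\ n\le N(y)<n+1\}|\le\kappa,\quad n\in\ZZ.
\end{equation*}
Then the function $F(x,y)=b(y)e(xN(y))$ on $\ZR\times\ZR^{d-1}$ satisfies
\begin{equation*}
\|\CX(\ZI_\ZB F)\|_1\lesssim\kappa^{1/(32d)}.
\end{equation*}
\end{lemma}

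\begin{proof}
Almost every oriented line has the form $t\mapsto(\alpha+\beta t,\,y_0+t\omega)$, where $\omega$ is a unit vector of $\ZR^{d-1}$ and $y_0\perp\omega$. In these coordinates the measure on lines is
\begin{equation*}
(1+\beta^2)^{-(d+1)/2}\,d\alpha\,d\beta\,dy_0\,d\omega,
\end{equation*}
and arc length is $(1+\beta^2)^{1/2}dt$. If the line meets $\ZB$, then $|y_0|\le1$ and $|\alpha|\le1+|\beta|$, and the intersection corresponds to an interval $J$ of length at most $2(1+\beta^2)^{-1/2}$.

The restriction of $F$ to the line is the function $h_{\alpha,\beta}$ of Lemma \ref{L31}, built from $b(y_0+t\omega)$ and $N(y_0+t\omega)$. Denote by $\mathcal I(y_0,\omega)$ the double integral in that lemma. By Parseval's identity and H\"older's inequality, the value of $\CX(\ZI_\ZB F)$ on the line is at most
\begin{equation*}
(1+\beta^2)^{1/2}\|\hat\ZI_J\|_{4/3}\|\hat h_{\alpha,\beta}\|_4\lesssim(1+\beta^2)^{3/8}\|\hat h_{\alpha,\beta}\|_4.
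\end{equation*}
The weight $(1+\beta^2)^{-d/2-1/8}$ is summable over the unit lattice squares meeting $\{|\alpha|\le1+|\beta|\}$. So Lemma \ref{L31} and H\"older's inequality give
\begin{equation*}
\|\CX(\ZI_\ZB F)\|_1^8\lesssim\int\mathcal I\,dy_0\,d\omega=C\iint_{Y\times Y}\frac{|y-y'|^{3/2-d}\,dy\,dy'}{(1+|N(y)-N(y')|)^{1/2}},
\end{equation*}
where we used polar coordinates in $\ZR^{d-1}$. For fixed $y$, the points $y'$ with $|N(y)-N(y')|\le\kappa^{-1/2}$ form a set of measure $O(\kappa^{1/2})$, and contribute $O(\kappa^{1/(4d-4)})$. The other points contribute $O(\kappa^{1/4})$.
\end{proof}

\begin{theorem}\label{T31}
There is $\gamma_0=\gamma_0(d)\in(0,1)$ such that every smooth function $g$ supported in a ball of radius $d$ satisfies
\begin{equation*}
\|\CX g\|_2\lesssim\|g\|_2^{1-\gamma_0}\|\hat g\|_\infty^{\gamma_0}.
\end{equation*}
\end{theorem}

\begin{proof}
We may suppose that $g$ is supported in $\ZB$ and $\|g\|_2=1$. Put $\tau=\|\hat g\|_\infty$. Note that $\CX|g|$ is the ordinary X-ray transform of $|g|$. By the Hardy--Littlewood--Sobolev inequality,
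\begin{equation*}
\big\|\CX|g|\big\|_2^2=C\iint\frac{|g(z)g(z')|}{|z-z'|^{d-1}}\,dz\,dz'\lesssim\|g\|_{2d/(d+1)}^2.
\end{equation*}
Interpolation with the trivial $L^\infty$ bound yields $\|\CX g\|_{2+2/d}\lesssim1$. Therefore it is enough to prove, for $\tau\le1$, that $\|\CX g\|_1\lesssim\tau^c$ with some $c=c(d)>0$.

Write $u(y,v,\lambda)=\int g(y+tv)e(-\lambda t)\,dt$ for $y\in v^\perp\cap\ZB$, and choose a Borel function $N(y,v)$ with $\CX g(y,v)\le2|u(y,v,N(y,v))|$. Let $0<\kappa\le1$. We say that an integer $n$ is popular for $v$ if
\begin{equation*}
|\{y\in v^\perp\cap\ZB:\ n\le N(y,v)<n+1\}|>\kappa.
\end{equation*}
Let $E_1$ be the set of pairs $(y,v)$ for which the integer part of $N(y,v)$ is popular, and let $E_0$ consist of the other pairs.

For a suitable $b$ with $|b|\le\ZI_{E_0}$, the functions $F_v(y+tv)=b(y,v)e(tN(y,v))$ satisfy $\int_{E_0}\CX g\le2|\langle g,\int F_v\,dv\rangle|$. Lemma \ref{L32} applies to each $F_v$ after a rotation. Thus
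\begin{equation}\label{a2}
\begin{split}
\Big(\int_{E_0}\CX g\Big)^2&\lesssim\iint|\langle\ZI_\ZB F_{v'},F_v\rangle|\,dv\,dv'\\
&\le\int\|\CX(\ZI_\ZB F_{v'})\|_1\,dv'\lesssim\kappa^{1/(32d)}.
\end{split}
\end{equation}

To treat $E_1$, consider the measure $d\mathfrak m=(|\hat g|^2+|\nabla\hat g|^2)\,d\xi$. Its mass is $O(1)$, and by Bernstein's inequality its density is $O(\tau^2)$. Put
\begin{equation*}
\mathfrak m^*(v)=\sup_n\mathfrak m\{\xi:\ n\le v\cdot\xi\le n+1\}.
\end{equation*}
We have $\sup_{[n,n+1]}|u|^2\lesssim\int_n^{n+1}(|u|^2+|\partial_\lambda u|^2)\,d\lambda$, and each $v$ has $O(1/\kappa)$ popular integers. Plancherel's theorem in $y$ then gives
\begin{equation*}
\int_{E_1}(\CX g)^2\lesssim\kappa^{-1}\int\mathfrak m^*(v)\,dv.
\end{equation*}
On the other hand,
\begin{align*}
\int\mathfrak m^*(v)^2\,dv&\le\iint\big|\{v:|v\cdot(\xi-\xi')|\le1\}\big|\,d\mathfrak m(\xi)\,d\mathfrak m(\xi')\\
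&\lesssim\iint\frac{d\mathfrak m(\xi)\,d\mathfrak m(\xi')}{|\xi-\xi'|}\lesssim\tau^{2/d},
\end{align*}
as one sees by splitting the last integral at $|\xi-\xi'|=\tau^{-2/d}$. Together with \eqref{a2} this implies
\begin{equation*}
\|\CX g\|_1\lesssim\kappa^{1/(64d)}+\kappa^{-1/2}\tau^{1/(2d)}.
\end{equation*}
It remains to take $\kappa=\tau^{1/(2d)}$.
\end{proof}

\section{Some properties of tiles}\label{S4}

In this section we fix a function
\begin{equation}\label{norm}
f\in\CD(\ZR^d),\quad\|f\|_\infty\le1,\quad\|f\|_1\le1.
\end{equation}
Let $\Omega_k$ be the family of cubes $\omega=2^{-k}([0,1)^d+z/3)$, $z\in\ZZ^d$. The union of these families splits into the $3^d$ grids
\begin{equation*}
\{2^{-k}([0,1)^d+z+(-1)^k\alpha):\ k\in\ZZ,\ z\in\ZZ^d\},\quad\alpha\in\{0,1/3,2/3\}^d.
\end{equation*}
Two cubes of one grid are nested or disjoint. Choose $\varphi\in C_c^\infty((0,1)^d)$ with $\sum_z\varphi(\xi-z/3)=1$, and put $f_\omega=\varphi(2^kD-z/3)f$. Then $\hat f_\omega$ is supported in $\omega$, and $f=\sum_{\omega\in\Omega_k}f_\omega$ for each $k$.

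A tile is a pair $P=(I_P,\omega_P)$, where $I_P$ is a standard dyadic cube of side $\ell_P=2^k$ and $\omega_P\in\Omega_k$. Let $x_P$ and $\xi_P$ be the centers of these cubes. Denote
\begin{equation*}
\pi_P(y)=(1+|y-x_P|/\ell_P)^{-d-1},\quad a(P)=\sup_y|f_{\omega_P}(y)|\pi_P(y),
\end{equation*}
and
\begin{equation*}
\BP_n=\{P:\ a(P)>2^{-n}\|\check\varphi\|_1\},\quad n\ge0.
\end{equation*}
By \eqref{norm}, $\BP_0$ is empty and $a(P)\lesssim\ell_P^{-d}$. In particular $\ell_P$ is bounded above on each $\BP_n$.

We write $P\le P'$ if $\omega_P$ and $\omega_{P'}$ are in the same grid, $I_P\subset I_{P'}$ and $\omega_P\supset\omega_{P'}$. Let $\BT_n$ be the set of maximal elements of $\BP_n$. Every tile of $\BP_n$ lies below an element of $\BT_n$.

\begin{lemma}\label{L41}
We have $\sum_{T\in\BT_n}|I_T|\lesssim4^n$.
\end{lemma}

\begin{proof}
Take finitely many tiles of $\BT_n$ from one grid, and let $\Sigma$ be the sum of their measures $|I_T|$. For each of them choose $y$ with $|f_{\omega_T}(y)|\pi_T(y)\gtrsim2^{-n}$, and write $f_{\omega_T}(y)$ as a convolution. This gives a function $u_T$ with spectrum in $\omega_T$ such that
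\begin{equation*}
|u_T|\lesssim\pi_T,\quad\langle f,u_T\rangle\ge2^{-n}|I_T|.
\end{equation*}
If $\ell_{T'}\le\ell_T$ and $\langle u_T,u_{T'}\rangle\ne0$, then $\omega_{T'}\supset\omega_T$ and $|\langle u_T,u_{T'}\rangle|\lesssim\int_{I_{T'}}\pi_T$. For fixed $T$ the cubes $I_{T'}$ of such tiles are disjoint, since otherwise two maximal tiles would be comparable. Hence $\|\sum u_T\|_2^2\lesssim\Sigma$. Since $\|f\|_2\le1$, we get $2^{-n}\Sigma\lesssim\Sigma^{1/2}$.
\end{proof}

\begin{definition}
Given $v\in\ZS$, a triple $(y,k,\lambda)\in\ZR^d\times\ZZ\times\ZR$ is $n$-heavy if there is $P\in\BP_n$ such that $\ell_P=2^k$, $y\in I_P$ and $\omega_P$ meets the slab
\begin{equation}\label{slab}
\{\xi:\ |v\cdot\xi-\lambda|\le4\cdot2^{-k}\}.
\end{equation}
Otherwise the triple is $n$-light.
\end{definition}

From now on $\nu$ is an $\varepsilon_d$-regular measure, where
\begin{equation*}
\varepsilon_d=\frac{\gamma_0}{48(d+1)}.
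\end{equation*}

\begin{theorem}\label{T41}
For every $n\ge0$ there is a Borel function $0\le H_n\lesssim1$ on $\ZR^d\times\ZS$ such that
\begin{equation}\label{b1}
|\theta(2^k(D_v-\lambda))f(y)|\le H_n(y,v),\quad\theta\in\{\psi,\phi\},
\end{equation}
whenever $(y,k,\lambda)$ is $n$-light for $v$. Moreover, for each $1<p<\infty$ there is $\gamma_p\in(0,1)$, depending only on $p$ and $d$, such that
\begin{equation}\label{b2}
\|H_n\|_{L^p(dy\,d\nu)}\lesssim2^{-\gamma_pn}.
\end{equation}
\end{theorem}

\begin{proof}
Fix $\theta$, a grid and an integer $j\ge1$. We consider only tiles from this grid. Define
\begin{equation*}
h_j(y,v)=\sup_{k,\lambda}\Big|\sum_{P\in\BP_j\setminus\BP_{j-1}:\ \ell_P=2^k,\ y\in I_P}\theta(2^k(D_v-\lambda))f_{\omega_P}(y)\Big|.
\end{equation*}
Each term here is $O(2^{-j})$, and it vanishes unless $\omega_P$ meets \eqref{slab}. We shall prove that, with $\gamma=\gamma_0/16$,
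\begin{equation}\label{b3}
h_j\lesssim2^{-\gamma j}\text{ outside a set of $dy\,d\nu$-measure }O(2^{-\gamma j}).
\end{equation}

Let $s=12j$. Divide $\BP_j\setminus\BP_{j-1}$ into clusters: two tiles belong to one cluster if they have the same cube $I$, of side $2^k$ say, and their frequency cubes lie in the same grid cube of side $2^{s-k}$. For a cluster $\BQ$ denote its spatial cube by $I_\BQ$, and put
\begin{equation*}
G_\BQ=\sum_{P\in\BQ}f_{\omega_P},\quad h_\BQ(y,v)=\ZI_{I_\BQ}(y)\sup_\lambda|\theta(2^k(D_v-\lambda))G_\BQ(y)|.
\end{equation*}

First we show that a slab usually meets few clusters. Let
\begin{equation*}
\Lambda(y)=\{\xi_T:\ T\in\BT_j,\ y\in I_T\},\quad\CN(y)=\#\Lambda(y).
\end{equation*}
By Lemma \ref{L41}, $\int\CN\lesssim4^j$. If $P\in\BP_j$ and $y\in I_P$, then $\omega_P$ contains a point of $\Lambda(y)$. Call $(y,v)$ bad if two distinct points $\xi,\xi'\in\Lambda(y)$ satisfy
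\begin{equation*}
|v\cdot(\xi-\xi')|\le(8+2\sqrt d)2^{-s}|\xi-\xi'|.
\end{equation*}
By \eqref{band}, for fixed $y$ the bad directions have $\nu$-measure
\begin{equation*}
\lesssim\min\{1,\CN(y)^22^{-s/2}\}\le\CN(y)2^{-3j}.
\end{equation*}
So the bad pairs have measure $O(2^{-j})$. Suppose that $(y,v)$ is not bad. If two cubes of $\Omega_k$ meet the slab \eqref{slab}, then points of $\Lambda(y)$ in these cubes are at distance less than $2^{s-k}$. Hence at most $3^d$ clusters contribute for each $(k,\lambda)$, and
\begin{equation}\label{b4}
h_j(y,v)\le3^d\sup_\BQ h_\BQ(y,v).
\end{equation}

Call $\BQ$ large if $\#\BQ>2^{j/2}$. For the other clusters $h_\BQ\lesssim2^{-j/2}$. To count the large ones, fix $y$ with $\CN(y)<\infty$, and let $n_k$ be the number of grid cubes of side $2^{-k}$ meeting $\Lambda(y)$. The sequence $n_k$ is nondecreasing and bounded by $\CN(y)$. The sum of $\#\BQ-1$ over the clusters of scale $2^k$ with $y\in I_\BQ$ is at most $n_k-n_{k-s}$. Summing in $k$ and integrating in $y$, we obtain
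\begin{equation}\label{b5}
\sum_{\BQ\text{ large}}\#\BQ\cdot|I_\BQ|\le2s\int\CN\lesssim j4^j.
\end{equation}

Next we claim that a large cluster with $K=\#\BQ$ satisfies
\begin{equation}\label{b6}
\iint h_\BQ^2\,dy\,d\nu\lesssim2^{-4\gamma j}\,4^{-j}K|I_\BQ|.
\end{equation}
After a dilation and a translation, $I_\BQ$ is a unit cube centered at the origin. For $P\in\BQ$ the function $e(-\xi_P\cdot y)f_{\omega_P}(y)$ has spectrum in $[-1/2,1/2]^d$ and is $O(2^{-j}(1+|y|)^{d+1})$. Its derivatives therefore obey the same bound. Using the integer translates of a smooth bump function as a partition of unity, write $G_\BQ=\sum_{z\in\ZZ^d}G_z$ with $G_z$ supported in $B(z,d)$. Integration by parts gives
\begin{equation*}
|\hat G_z(\xi)|\lesssim2^{-j}(1+|z|)^{d+1}\sum_{P\in\BQ}(1+|\xi-\xi_P|)^{-d-1}.
\end{equation*}
The last sum is $O(1)$ and has integral $O(K)$. So by Theorem \ref{T31},
\begin{equation*}
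\|\CX G_z\|_2\lesssim2^{-j}(1+|z|)^{d+1}K^{(1-\gamma_0)/2}.
\end{equation*}
For $y\in I_\BQ$, the integral
\begin{equation*}
\theta(D_v-\lambda)G_z(y)=\int\check\theta(t)e(\lambda t)G_z(y-tv)\,dt
\end{equation*}
is over an interval of bounded length on which $|t|\ge|z|-2d$. On this interval $\check\theta$ coincides with a function whose Fourier transform has $L^1$ norm $O((1+|z|)^{-2d-2})$. Thus the integral is $O((1+|z|)^{-2d-2}\CX G_z(y,v))$. Summation in $z$ yields
\begin{equation}\label{b7}
\iint h_\BQ^2\,dy\,dv\lesssim4^{-j}K^{1-\gamma_0}.
\end{equation}

To pass from $dv$ to $d\nu$, note that a modulation of $G_\BQ$ does not change $h_\BQ$. So we may suppose that $|\xi_P|\lesssim2^s$ on $\BQ$. Since $K\le2^{sd}$, we then have $|\nabla G_\BQ(y)|\lesssim2^{-j}r^{-1}(1+|y|)^{d+1}$, where $r=2^{-s(d+1)}$. Hence $h_\BQ(y,v)\le h_\BQ(y,v')+O(2^{-j})$ for $|v-v'|\le r$. Averaging in $v'$ and using the regularity of $\nu$, we get
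\begin{equation*}
\iint h_\BQ^2\,dy\,d\nu\lesssim r^{-\varepsilon_d}\iint h_\BQ^2\,dy\,dv+4^{-j}.
\end{equation*}
Here $r^{-\varepsilon_d}=2^{\gamma_0j/4}$, while $K^{-\gamma_0}\le2^{-\gamma_0j/2}$. So \eqref{b7} implies \eqref{b6}.

By \eqref{b5} and \eqref{b6}, the sum of $\iint h_\BQ^2\,dy\,d\nu$ over the large clusters is $O(j2^{-4\gamma j})$. Chebyshev's inequality and \eqref{b4} now give \eqref{b3}.

Finally put
\begin{equation*}
H_n(y,v)=\min\Big\{CM_vf(y),\ \sum_{\theta,\text{ grids}}\ \sum_{j>n}h_j(y,v)\Big\},
\end{equation*}
where $C$ is large enough. If $(y,k,\lambda)$ is $n$-light, each tile that contributes to the left side of \eqref{b1} belongs to $\BP_j\setminus\BP_{j-1}$ for some $j>n$. This proves \eqref{b1}. By \eqref{b3}, $H_n\lesssim2^{-\gamma n}$ outside a set of measure $O(2^{-\gamma n})$. Since $H_n\lesssim M_vf\le1$, for $p_1=(p+1)/2$ we have
\begin{equation*}
\iint H_n^p\,dy\,d\nu\lesssim2^{-\gamma n}+2^{-\gamma n(p-p_1)}\iint(M_vf)^{p_1}\,dy\,d\nu.
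\end{equation*}
The last integral is $O(1)$ by \eqref{norm}, and \eqref{b2} follows.
\end{proof}

\section{Preliminary properties of face operators}\label{S5}

For an integer $l\ge1$ let $\Gamma_k^l$ be the multiplier with symbol $\sigma_k(\xi)\Phi(2^{k-l}\xi)$. Let $\tilde\Gamma_k^l$ be the same multiplier with the factor $\psi$ omitted from \eqref{sigma}. Both depend on $v,W,\lambda,\mu$. Denote by $\BM$ the sum of all compositions of at most $m+3$ operators from the list $M,M_v,M_{w_1},\dots,M_{w_m}$. It satisfies I1).

\begin{lemma}\label{L51}
For any $N>0$ the kernels of $\Gamma_k^l$, $\tilde\Gamma_k^l$ and $\Gamma_k^l\phi(2^iD_v)$, $i\le k+5$, are bounded by
\begin{equation}\label{ker}
C_N2^{(l-k)d}(1+2^{-k}|y|)^{-N}.
\end{equation}
Besides,
\begin{equation}\label{pt}
|\Gamma_k^lg|+|\tilde\Gamma_k^lg|\lesssim l^m\BM g.
\end{equation}
\end{lemma}

\begin{proof}
By scaling let $k=0$. The symbols are supported in $2^{l+1}\ZB$ and have uniformly bounded derivatives of each order, which gives \eqref{ker}. On this ball the factor $\chi(w_j\cdot\xi-\mu_j)$ equals $\beta(w_j\cdot\xi)$, where $\beta(u)=\chi(u-\mu_j)\phi(2^{-l-1}u)$. Since $\|\beta\|_1\lesssim2^l$ and $\|\beta'\|_1+\|\beta''\|_1\lesssim1$, we have
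\begin{equation*}
|\check\beta(t)|\lesssim\min\{2^l,|t|^{-1},t^{-2}\}.
\end{equation*}
The right side decreases in $|t|$ and has integral $O(l)$, so $|\beta(D_{w_j})g|\lesssim lM_{w_j}g$. The factors $\psi$ and $\Phi$ are dominated by $M_v$ and $M$.
\end{proof}

\begin{lemma}\label{L52}
The operator $U_lg=\sup_{\lambda,\mu,J}|\sum_{k\in J}\Gamma_k^lg|$ satisfies
\begin{equation*}
\|(U_lg_T)_T\|_{L^p(\ell^q)}\lesssim l^{m+1}\|(g_T)_T\|_{L^p(\ell^q)},\quad1<p,q<\infty.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $\lambda,\mu,J$ and write $\mu_0=\lambda$. There are $O(l)$ integers $k$ such that $1<2^k|\mu_j|\le2^{l+3}$ for some $0\le j\le m$. By \eqref{pt} they contribute $O(l^{m+1}\BM g)$. The rest of $J$ consists of at most $m+2$ intervals. On each of them, and for each $j$, one of the following cases holds throughout.

If $2^k|\mu_j|>2^{l+3}$, the $j$-th factor of \eqref{sigma} is constant on the support of $\Phi(2^{k-l}\xi)$. The constant is $0$ for $j=0$. For $j\ge1$ it is $0$ or $1$ according to the sign of $\mu_j$.

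If $2^k|\mu_j|\le1$, we replace $\mu_j$ by $0$. For $|a|\le1$ the functions $\chi(\cdot-a)-\chi$ and $\psi(\cdot-a)-\psi$ are supported in $[-2,1]$, and they and their derivatives are $O(|a|)$. As in the proof of \eqref{pt}, the error is $O(2^k|\mu_j|l^m\BM g)$. Its sum over these $k$ is $O(l^m\BM g)$.

Thus it remains to estimate $\sup_J|\sum_{k\in J}\tau_kg|$ for the $2^m$ families
\begin{equation*}
\tau_k=\psi(2^kD_v)\Phi(2^{k-l}D)\prod_{j\in E}\chi(2^kD_{w_j}),\quad E\subset\{1,\dots,m\}.
\end{equation*}
They satisfy \eqref{pt}, and the symbol of $\tau_k$ is supported where $2^{-k-2}\le|v\cdot\xi|\le2^{-k}$. By monotone convergence we may suppose that $J$ lies in a fixed finite interval $J_0$. Put $R=\sum_{k\in J_0}\tau_k$. For any $a\in\ZZ$,
\begin{equation*}
\sum_{k\in J_0,\ k\ge a}\tau_kg=\phi(2^aD_v)Rg-\sum_{k\in J_0,\ a-3\le k<a}\phi(2^aD_v)\tau_kg.
\end{equation*}
So the supremum is $O(M_vRg+l^mM_v\BM g)$. Choose $\Delta_k$ as in I2) with $\tau_k=\Delta_k\tau_k\Delta_k$. Applying I2), then \eqref{pt} and I1), and then I2) again, we see that $R$ has norm $O(l^m)$ on $L^p(\ell^q)$. This completes the proof.
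\end{proof}

Put $C_1=5+\sqrt d$.

\begin{lemma}\label{L53}
Let $W=W(v)$ be a Borel function, let $l\ge2$, and set
\begin{equation*}
U_l'g(x,v)=\sup\Big|\sum_{k\in J}(\Gamma_k^l-\Gamma_k^{l-1})g(x)\Big|,
\end{equation*}
where the supremum is over all $\lambda,\mu,J$ such that $2^k|\lambda|\le2C_1$ for $k\in J$. For each $1<p<\infty$ there is $c_p\in(0,1)$ such that
\begin{equation*}
\|U_l'g\|_{L^p(dx\,d\nu)}\lesssim2^{-c_pl}\|g\|_p.
\end{equation*}
\end{lemma}

\begin{proof}
On the support of the symbol of $\Gamma_k^l-\Gamma_k^{l-1}$ we have $|\xi|\ge2^{l-1-k}$ and $|v\cdot\xi|\le(1+2C_1)2^{-k}$. So for each $v$ we may first restrict $\hat g$ to a cone $|v\cdot\xi|\le C2^{-l}|\xi|$. Since $U_l'\le U_l+U_{l-1}$, Lemma \ref{L52}, Plancherel's theorem and \eqref{band} give
\begin{equation*}
\|U_l'g\|_{L^2(dx\,d\nu)}\lesssim l^{m+1}2^{-l/4}\|g\|_2.
\end{equation*}
For every other exponent in $(1,\infty)$ Lemma \ref{L52} gives the bound $O(l^{m+1})$. The lemma follows by Marcinkiewicz interpolation.
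\end{proof}

\section{Proof of main theorems}\label{S6}

\begin{proof}[Proof of Theorem \ref{T4}]
By continuity and monotone convergence we may let $W,\lambda,\mu,J$ run over finite sets, provided the bound does not depend on them. The maximum over $W$ is then attained at a Borel function $W(v)$. So we fix an arbitrary Borel function $W(v)$ and a finite set of triples $(\lambda,\mu,J)$, with $J\subset[-L,L]$ say, and consider the sublinear operator
\begin{equation*}
\CC f(x,v)=\max_{\lambda,\mu,J}\Big|\sum_{k\in J}\sigma_k(D)f(x)\Big|.
\end{equation*}
We first treat $X=\ZR^d$. It is enough to prove for every $1<p<\infty$ that
\begin{equation}\label{goal}
\|\CC f\|_{L^p(dx\,d\nu)}\lesssim1\quad\text{for $f$ satisfying \eqref{norm}}.
\end{equation}
Indeed, $\CC$ is continuous from $L^2(dx)$ to $L^2(dx\,d\nu)$. By approximation and Fatou's lemma, \eqref{goal} extends to indicators of sets of measure at most $1$. Dyadic dilations preserve our class of operators, so $\|\CC\ZI_F\|_p\lesssim|F|^{1/p}$ for every set $F$ of finite measure. The Stein--Weiss theorem \cite[Ch.~V]{SW} turns these restricted estimates for all $p$ into strong ones.

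\medskip
\emph{Step 1: grouping the scales.} Let $\BF_n=\BT_0\cup\dots\cup\BT_n$. For fixed $v$ put $\lambda_T=v\cdot\xi_T$ and
\begin{equation*}
\delta_n(x,\lambda)=\inf\big\{\ell_T^{-1}+|\lambda-\lambda_T|:\ T\in\BF_n,\ |x-x_T|\le(2^n+\sqrt d)\ell_T\big\}.
\end{equation*}
Then $\infty=\delta_0\ge\delta_1\ge\dots$, each $\delta_n$ is positive, and $\delta_n(x,\lambda)\le\delta_n(x,\tilde\lambda)+|\lambda-\tilde\lambda|$. We also have
\begin{equation}\label{c1}
(y,k,\lambda)\text{ is $n$-heavy},\ |x-y|\le2^{n+k}\ \Longrightarrow\ 2^k\delta_n(x,\lambda)\le C_1.
\end{equation}
To see this, take the tile $P$ from the definition of a heavy triple and $T\in\BT_n$ with $T\ge P$. Then $y\in I_T$, $\ell_T\ge2^k$ and $\xi_T\in\omega_P$, so $|\lambda-\lambda_T|\le(4+\sqrt d)2^{-k}$.

Given $x,\lambda,\mu,J$, consider the disjoint intervals of integers
\begin{equation*}
J_n=\{k\in J:\ 2^k\delta_{n+1}(x,\lambda)\le C_1<2^k\delta_n(x,\lambda)\},\quad n\ge0.
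\end{equation*}
If $k\in J$ is in none of them, then by \eqref{c1} the triple $(x,k,\lambda)$ is $n$-light for all $n$. In that case $f_\omega=0$ for every $\omega\in\Omega_k$ meeting \eqref{slab}, and so $\sigma_k(D)f=0$. Thus it suffices to estimate the sum over $J_n$, uniformly in $\lambda,\mu,J$, by a function whose norm decays exponentially in $n$.

Fix $n$. For $T\in\BF_{n+1}$ let $B_T$ be the closed ball with center $x_T$ and radius $(2^{n+1}+\sqrt d)\ell_T$, and let $g_T(y)=e(-\xi_T\cdot y)f(y)$. By Lemma \ref{L41},
\begin{equation}\label{c2}
\CN_n=\sum_{T\in\BF_{n+1}}\ZI_{3B_T}\quad\text{satisfies}\quad\|\CN_n\|_1\lesssim2^{(d+2)n}.
\end{equation}
If $J_n\ne\varnothing$, we can choose $T\in\BF_{n+1}$ such that
\begin{equation}\label{c3}
x\in B_T,\quad\ell_T^{-1}+|\lambda-\lambda_T|\le2\delta_{n+1}(x,\lambda).
\end{equation}
Below, the operators $\Gamma$ have the parameters $\lambda'=\lambda-\lambda_T$ and $\mu_j'=\mu_j-w_j\cdot\xi_T$. For $k\in J_n$ we have $2^k|\lambda'|\le2C_1$ and $2^k\le2C_1\ell_T$. Set
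\begin{equation*}
l_n=\lceil2(d+3)/c_p\rceil(n+1),\quad\Gamma_k=\Gamma_k^{l_n}.
\end{equation*}
Then
\begin{equation}\label{c4}
\Big|\sum_{k\in J_n}\sigma_k(D)f(x)\Big|\le\Big|\sum_{k\in J_n}\Gamma_kg_T(x)\Big|+\sum_{l>l_n}\Big|\sum_{k\in J_n}(\Gamma_k^l-\Gamma_k^{l-1})g_T(x)\Big|.
\end{equation}

\medskip
\emph{Step 2: the terms with $l>l_n$.} Let $\kappa=c_p/(2d)$, and let $g_{T,l}$ be the restriction of $g_T$ to the ball $2^{1+\kappa l}B_T$. By \eqref{ker} with $N$ large and $|f|\le1$, the function $g_T-g_{T,l}$ contributes to the $l$-th term at most
\begin{equation*}
C\sum_{k:\ 2^k\le2C_1\ell_T}2^{ld}\Big(\frac{2^k}{2^{\kappa l}\ell_T}\Big)^{N-d}\lesssim2^{-l}.
\end{equation*}
So the last sum in \eqref{c4} is dominated by a constant multiple of
\begin{equation*}
\sum_{l>l_n}\Big(\sum_{T\in\BF_{n+1}}\big(U_l'g_{T,l}(x,v)+2^{-l}\ZI_{B_T}(x)\big)^p\Big)^{1/p}.
\end{equation*}
We have $\|g_{T,l}\|_p\lesssim2^{c_pl/2}|B_T|^{1/p}$. By Lemma \ref{L53} and \eqref{c2}, the $L^p(dx\,d\nu)$ norm of this majorant is
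\begin{equation}\label{c5}
\lesssim2^{-c_pl_n/2}\,2^{(d+2)n}\le2^{-n}.
\end{equation}

\medskip
\emph{Step 3: single scales.} In Steps 3--5 the direction $v$ is fixed, and we write $H_n$ for $H_n(\cdot,v)$. Let $k\in J_n$ and $u=\psi(2^k(D_v-\lambda'))g_T$. By \eqref{c1} and \eqref{b1}, $|u|\le H_n$ on $B(x,2^{n+k})$. Everywhere else $|u|\lesssim M_vf$. Since $\Gamma_kg_T=\tilde\Gamma_k^{l_n}u$, we can apply \eqref{pt} inside the ball and \eqref{ker} outside it. With $N$ large this gives
\begin{equation}\label{c6}
|\Gamma_kg_T(x)|\lesssim(n+1)^m\BM H_n(x)+2^{-n}\BM f(x).
\end{equation}

Call $k\in J_n$ inner if
\begin{equation*}
2^k\delta_{n+1}(x,\lambda)\le1/16\quad\text{and}\quad2^k\delta_n(x,\lambda)>5C_1.
\end{equation*}
The inner scales form an interval. Only $O(1)$ elements of $J_n$ are not inner, and we estimate those by \eqref{c6}. For inner $k$, \eqref{c3} implies
\begin{equation}\label{c7}
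2^k\le\ell_T,\quad2^k|\lambda'|\le1/8,\quad2^k\delta_n(x,\lambda_T)>4C_1.
\end{equation}

\medskip
\emph{Step 4: a small substitute for $g_T$.} For each $T\in\BF_{n+1}$ we construct a function $h_T$ which does not depend on $x,\lambda,\mu,J$. Put
\begin{equation*}
\rho(y)=\max\Big\{2^{-L-2},\ \sup_{(z,i)}\big(2^i-2^{-n}|y-z|\big)\Big\},
\end{equation*}
where the supremum is over all $(z,i)$ such that $(z,i,\lambda_T)$ is $n$-heavy. The function $\rho$ is positive, bounded and $2^{-n}$-Lipschitz.

Take a nonnegative $\eta\in C_c^\infty(1/4,1)$ with $\sum_{i\in\ZZ}\eta(2^{-i}t)=1$ for $t>0$. Take also a $(2^n\ell_T)^{-1}$-Lipschitz function $\zeta$ with $\ZI_{2B_T}\le\zeta\le\ZI_{3B_T}$. Define
\begin{equation*}
\eta_i=\zeta\cdot\eta(2^{-i}\rho),\quad E_i=\{\eta_i\ne0\},\quad h_T=\sum_{i:\ 2^i\le\ell_T}\phi(2^iD_v)(\eta_ig_T).
\end{equation*}
Only finitely many $\eta_i$ are nonzero. On $E_i$ we have $2^{i-2}<\rho<2^i$, so $\sum_i\ZI_{E_i}\le2\ZI_{3B_T}$. If $y\in E_i$, the triple $(y,i,\lambda_T)$ is $n$-light, since otherwise $\rho(y)\ge2^i$. Thus \eqref{b1} gives
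\begin{equation*}
\sum_i\eta_i|\phi(2^iD_v)g_T|\le\ZI_{3B_T}H_n.
\end{equation*}
For $2^i\le\ell_T$ we have
\begin{equation*}
|\eta_i(y)-\eta_i(z)|\lesssim2^{-n-i}|y-z|\big(\ZI_{E_i}(y)+\ZI_{E_i}(z)\big).
\end{equation*}
Commuting $\eta_i$ with $\phi(2^iD_v)$, we therefore get
\begin{equation*}
|h_T|\lesssim\ZI_{3B_T}(H_n+2^{-n}M_vf)+2^{-n}\sum_iA_i^v(\ZI_{E_i}|f|).
\end{equation*}
Choose $q\ge2p$ with $(d+2)/q\le\gamma_p/4$, and define $\tilde p\in(p,2p]$ by $1/p=1/q+1/\tilde p$. Lemma \ref{L52}, \eqref{dual}, H\"older's inequality and \eqref{c2} yield
\begin{equation}\label{c8}
\begin{split}
\big\|\sup_TU_{l_n}h_T\big\|_p&\lesssim(n+1)^{m+1}\|(h_T)_T\|_{L^p(\ell^q)}\\
&\lesssim(n+1)^{m+1}\big\|\CN_n^{1/q}(H_n+2^{-n}M_vf)\big\|_p\\
&\lesssim(n+1)^{m+1}2^{\gamma_pn/4}\big(\|H_n\|_{\tilde p}+2^{-n}\big).
\end{split}
\end{equation}
This controls the sum of $\Gamma_kh_T(x)$ over the inner scales.

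\medskip
\emph{Step 5: the error of the substitution.} Let $T$ be as in \eqref{c3} and let $k$ be inner. If $(z,i,\lambda_T)$ is $n$-heavy and $2^i-2^{-n}|x-z|>0$, then \eqref{c1} and \eqref{c7} give $2^i<2^{k-2}$. Since $k\ge-L$, it follows that $\rho(x)\le2^{k-2}$. The Lipschitz property of $\rho$ then implies
\begin{equation}\label{c9}
|x-y|\ge2^{n+i-3},\quad y\in E_i,\ i>k.
\end{equation}
By \eqref{c7}, the symbol of $\Gamma_k$ is supported where $2^{-k-3}\le|v\cdot\xi|\le2^{1-k}$. So $\Gamma_k\phi(2^iD_v)$ equals $\Gamma_k$ for $i\le k$ and vanishes for $i\ge k+5$. Since $\sum_i\eta_i=\zeta$ and $2^k\le\ell_T$, we obtain
\begin{multline*}
\Gamma_k(g_T-h_T)=\Gamma_k\big((1-\zeta)g_T\big)+\sum_{i>k}\Gamma_k(\eta_ig_T)\\
-\sum_{k<i<k+5,\ 2^i\le\ell_T}\Gamma_k\phi(2^iD_v)(\eta_ig_T).
\end{multline*}
The function $1-\zeta$ vanishes on $B(x,2^n\ell_T)$. Using this, \eqref{c9}, \eqref{ker} and $|f|\le1$, for $N>d+1$ we get
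\begin{equation*}
|\Gamma_k(g_T-h_T)(x)|\lesssim2^{l_nd-n(N-d-1)}\Big(\frac{2^k}{\ell_T}+\sum_{i>k}2^{k-i}A_i\eta_i(x)\Big).
\end{equation*}
Take $N$ large and sum over the inner scales. The result is $O(2^{-(d+3)n}Z_T(x))$, where $Z_T=\ZI_{B_T}+\sum_iA_i\eta_i$. By \eqref{dual}, $\|Z_T\|_p^p\lesssim|B_T|$. So \eqref{c2} gives
\begin{equation}\label{c10}
2^{-(d+3)n}\big\|\sup_TZ_T\big\|_p\lesssim2^{-n}.
\end{equation}

\medskip
\emph{Step 6: conclusion.} By \eqref{c6}, \eqref{c8} and \eqref{c10}, for each $v$ the first term on the right of \eqref{c4} has a majorant with $L^p(dx)$ norm
\begin{equation*}
\lesssim(n+1)^{m+1}2^{\gamma_pn/4}\big(\|H_n(\cdot,v)\|_p+\|H_n(\cdot,v)\|_{\tilde p}+2^{-n}\big).
\end{equation*}
Since $H_n\lesssim1$ and $p<\tilde p\le2p$, \eqref{b2} implies $\|H_n\|_{L^{\tilde p}(dy\,d\nu)}\lesssim2^{-\gamma_pn/2}$. Hence the $L^p(\nu)$ norm of the displayed expression is $O((n+1)^{m+1}2^{-\gamma_pn/4})$. Adding \eqref{c5} and summing over $n$, we obtain \eqref{goal}. This proves the theorem for $\ZR^d$.

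The periodic case follows by the usual transference (cf.\ \cite{KT}). Take $f\in\CD(\ZT^d)$ and $u\in\CD(\ZR^d)$ with $\|u\|_p=1$, and put $u_R(x)=R^{-d/p}u(x/R)$. Since the symbols are smooth, for each $v$ and each of the finitely many parameters
\begin{equation*}
\|\sigma_k(D)(u_Rf)-u_R\,\sigma_k(D)f\|_{L^p(\ZR^d)}\to0,\quad R\to\infty.
\end{equation*}
Also $\|u_Rg\|_{L^p(\ZR^d)}\to\|g\|_{L^p(\ZT^d)}$ for every continuous periodic $g$. It remains to apply the Euclidean estimate to $u_Rf$ and use Fatou's lemma in $v$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
For $g\in\CD(X)$ put $\|g\|_{v,m}=\sup_W\|\CC_{v,W}g\|_p$, where $W$ consists of $m$ vectors. This is a lower semicontinuous function of $v$.

Let $u_0,\dots,u_m$ be the vectors of $V\cup(-V)$, and write $t_i=u_i\cdot\xi-\lambda_i$. The product $Q_k=\prod_i\chi(2^kt_i)$ tends to $0$ as $k\to-\infty$, and to the indicator of $\{\xi:t_i<0\text{ for all }i\}$ as $k\to+\infty$. Moreover,
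\begin{equation*}
Q_{k+1}-Q_k=\sum_{i=0}^m\psi(2^kt_i)\prod_{j<i}\chi(2^kt_j)\prod_{j>i}\chi(2^k\cdot2t_j).
\end{equation*}
The $i$-th term has the form \eqref{sigma}, with $v=u_i$ and with $w_j$ equal to $u_j$ or $2u_j$. Each $V$-polytope is a decreasing limit of such open polytopes. Hence
\begin{equation}\label{d1}
\|S_V^*g\|_p\le\sum_{i=0}^m\|g\|_{u_i,m},\quad g\in\CD(X).
\end{equation}

Now write $f\in L^p(X)$ as $f=\sum_jf_j$, where $f_j\in\CD(X)$ and $\sum_j\|f_j\|_p\le2\|f\|_p$. Then $S_V^*f\le\sum_jS_V^*f_j$ everywhere. Each column of a random rotation is uniformly distributed on $\ZS$, and normalized surface measure is $\varepsilon_d$-regular. So \eqref{d1} and Theorem \ref{T4} imply Theorem \ref{T2}.

To prove Theorem \ref{T1}, consider the Borel set
\begin{equation*}
\CE_0=\bigcup_{m\ge1}\Big\{v\in\ZS:\ \sum_j\|f_j\|_{v,m}=\infty\Big\}.
\end{equation*}
By Theorem \ref{T4}, $\nu(\CE_0)=0$ for every $\varepsilon_d$-regular $\nu$. By Frostman's lemma \cite[Ch.~8]{Mat}, any Borel subset of $\ZS$ of dimension greater than $d-1-\varepsilon_d$ carries such a measure. Therefore $\CE=\CE_0\cup(-\CE_0)$ has dimension at most $d-1-\varepsilon_d$.

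If $V\cap\CE=\varnothing$, then \eqref{d1} gives $\sum_j\|S_V^*f_j\|_p<\infty$, and so $S_V^*f\in L^p$. Since $S_\Pi f_j=f_j$ for large $\Pi$, for any $j_0$ we have
\begin{equation*}
\limsup_{\Pi\to\ZR^d}|S_\Pi f-f|\le2\sum_{j>j_0}S_V^*f_j\quad\text{a.e.}
\end{equation*}
The right side tends to $0$ almost everywhere as $j_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may suppose that $p<\infty$. Apply Theorem \ref{T1} on $\ZR^d$, take $\Theta$ with $V(\Theta)\cap\CE=\varnothing$, and put $F=f\circ\Theta$. For rectangles $\Pi$ parallel to the coordinate axes we have $S_\Pi F(x)=S_{\Theta\Pi}f(\Theta x)$. So for almost every $x$ these partial integrals are bounded and tend to $F(x)$ as $\Pi\to\ZR^d$.

Choose $a\in C_c^\infty(\ZR^d)$ equal to $\prod_i\pi z_i/\sin\pi z_i$ when $\max_i|z_i|\le r+1/2$. On this cube the Dirichlet kernel of order $(N_1,\dots,N_d)$ equals $a\check\ZI_\Pi$, where $\Pi=\prod_i[-N_i-1/2,N_i+1/2]$. Hence the rectangular partial sum of the Fourier series of $F$ at $x\in[-1/2,1/2]^d$ is
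\begin{equation*}
\int_{\ZR^d}\hat a(\tau)S_{\Pi+\tau}F(x)\,d\tau.
\end{equation*}
By dominated convergence it tends to $a(0)F(x)=F(x)$ for almost every $x$ as $\min_iN_i\to\infty$.
\end{proof}

\end{document}
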